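\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bS}{\mathbf S}
\newcommand{\one}{\mathbf 1}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\fin}{\ $\bullet$\par\medskip}

\begin{document}

\begin{center}
{\large\bf HILBERT BASIS THEOREM FOR QUANTUM LIE ALGEBRAS
AND BRAIDED TENSOR CATEGORIES}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
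The quadratic relations of a quantum Lie algebra are given by a solution $\sigma$
of the Yang--Baxter equation. We show that the basic finiteness theorems for
enveloping algebras hold for every invertible and skew-invertible $\sigma$, over
any field. Covariant ideals satisfy the ascending chain condition, the Hilbert
series is rational, and the bar homology is finite-dimensional in each degree.
For fixed $j$, the dimensions of the homology groups $H_j(B_n,V^{\ot n})$ of the
braid groups eventually satisfy a linear recurrence. These facts follow from the
Hilbert basis theorem and the Hilbert--Serre theorem, which we prove for braided
tensor categories of moderate growth. The category need not be symmetric,
semisimple or finite.
\end{abstract}

\section{Introduction}

A bicovariant calculus on a Hopf algebra \cite{Wor} has a quantum Lie algebra
$\cU$ of vector fields, with relations
$\chi_i\chi_j-\sigma_{ij}^{km}\chi_k\chi_m=C_{ij}^k\chi_k$. Gorbounov, Isaev and
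Ogievetsky \cite{GIO} identified its standard complex with a subcomplex of the bar
complex. For an ordinary Lie algebra this embedding, together with the
Poincar\'e--Birkhoff--Witt theorem, shows that the homology is finite-dimensional.
The same theorem shows that the enveloping algebra is Noetherian and has a rational
Hilbert series. These arguments are not available for general $\sigma$: the standard
complex need not be a resolution, and $\cU$ may grow exponentially \cite{Gur}.
A general quadratic algebra has none of the three finiteness properties \cite{PP}.

We prove that every quantum Lie algebra with invertible and skew-invertible $\sigma$
has all three, the Noetherian property being taken for covariant ideals. The
underlying theorem says that \emph{every finitely generated commutative algebra in a
braided tensor category of moderate growth is Noetherian}.

Rationality of the Hilbert series has been proved for Hecke symmetries, under
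restrictions on the parameter or on the symmetry, by Ph\`ung H\^o Hai, Davydov and
Skryabin \cite{Hai,Dav,Sk2}. The Hilbert basis property of tensor categories was
introduced by Venkatesh \cite{Ven}, who proved it for symmetric fusion categories.
For symmetric categories of moderate growth it follows from Deligne's theorem
\cite{De2} in characteristic zero, and it has been obtained under further hypotheses
in characteristic $p$; see \cite{CEO,Cou}. Finiteness theorems for
$H_j(B_n,V^{\ot n})$ are known for the permutation braidings that describe Hurwitz
spaces \cite{EVW,BM,LL}.

We borrow several ideas. The comparison of $n!$ with the exponential growth of tensor
powers goes back to Deligne, and was used for braids by Etingof and Penneys \cite{EP}.
The extremal argument of Section 3 is in the spirit of Skryabin's projectivity theorem
\cite{Sk1}; for related results on exactness and rigidity see \cite{CST,CS,McR}.
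Section 4 imitates the boundary of the wonderful compactification \cite{DP}.
Filtrations of the kind used in Section 5 were applied to triangular braidings by
Ufer \cite{Uf}.

The sections are arranged as follows. Section 2 fixes notation and states the two
main theorems. In Section 3 we attach a tensor category to any prime ideal. In
Section 4 we use it to put the braiding in block triangular form. In Section 5 we pass
to the diagonal blocks and show that this can be done only finitely many times.
Section 6 treats the case where the process stops and completes the proofs. Section 7
gives the consequences for quantum Lie algebras and braid groups, and Section 8 is a
summary.

\section{Definitions and notation}

{\bf 2.1.} Let $V$ have the basis $\chi_1,\dots,\chi_N$ over a field $\Bbbk$, and put
$\widetilde V=\Bbbk\chi_0\oplus V$. As in \cite{GIO}, the algebra $\cU$ is a
\emph{quantum Lie algebra} if the operator
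\[
R(\chi_i\ot\chi_j)=\sigma_{ij}^{km}\chi_k\ot\chi_m+C_{ij}^k\,\chi_0\ot\chi_k,
\]
extended by the flip on tensors containing $\chi_0$, satisfies the braid relation.
We assume that $\sigma$ is \emph{rigid}: it is invertible, and so is the matrix
$\sigma_{ij}^{km}$ with rows $(i,k)$ and columns $(j,m)$. This holds for every
finite-dimensional bicovariant calculus on a Hopf algebra with bijective antipode.
Then $R$ is rigid too. Indeed, the two determinants in question are unchanged by
rescaling $\chi_0$, so they can be computed at $C=0$.

\medskip
{\bf 2.2.} A \emph{tensor category} is a $\Bbbk$-linear abelian rigid monoidal category
with objects of finite length and $\End(\one)=\Bbbk$ \cite{EGNO}. Tensor functors are
exact, hence faithful. Subcategories are generated under sums, tensor products, duals
and subquotients. A category has \emph{moderate growth} if the length of $X^{\ot n}$
is at most exponential in $n$ for every $X$. A \emph{dimension function} is a ring
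homomorphism $d$ from the Grothendieck ring to $\mathbb R$ which is positive on nonzero
objects. We write $\cZ(\cD)$ for the Drinfeld centre. We use three known facts.

\begin{itemize}
\item[(F1)] If all objects of a tensor category are subquotients of sums of copies of
one object, the category is finite \cite[Prop.~2.14]{De1}.
\item[(F2)] Let $\Bbbk$ be algebraically closed. The centre of a finite tensor category
is finite. A tensor functor $F$ between finite tensor categories preserves projectives
if every object of the target is a subquotient of some $FX$ \cite{EO}.
\item[(F3)] In an abelian monoidal category with biexact tensor product, kernels and
cokernels of morphisms between rigid objects are rigid \cite[\S2]{BEO}.
\end{itemize}

Let $\cC$ be braided, with braiding $c$. Algebras are taken in $\Ind\cC$. An algebra
is \emph{commutative} if its product $\mu$ satisfies $\mu c=\mu$. The free commutative
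algebra on $V\in\cC$ is
\[
S(V)=T(V)\big/\big(\im(1-c_{V,V})\big).
\]

\hd{Theorem 1.} {\it Let $\cC$ be a braided tensor category of moderate growth over any
field. Finitely generated modules over finitely generated commutative algebras in
$\cC$ satisfy the ascending chain condition. For each $V\in\cC$ the length of $S^n(V)$
is bounded by a polynomial in $n$.}

\hd{Theorem 2.} {\it Suppose in addition that $\Bbbk$ is algebraically closed and that
$d$ is a dimension function on $\cC$. For every finitely generated graded
$S(V)$-module $M=\bigoplus_{n\ge0}M_n$,
\begin{equation}\label{rat}
\sum_n d(M_n)z^n=\frac{p(z)}{\prod_{i=1}^r(1-\lambda_iz^{a_i})},
\end{equation}
where $p$ is a polynomial, the $a_i$ are positive integers and the $\lambda_i$ are
positive real numbers.}

\medskip
{\bf 2.3.} Modules over a commutative algebra $A$ form a monoidal category with right
exact tensor product. We write $X$ also for the free module $X\ot A$. Free modules are
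rigid. The category of modules is not braided in general. However, $c$ induces
isomorphisms
\[
e_{X,M}:X\ot M\to M\ot X\qquad(X\in\cC)
\]
which are multiplicative, natural for morphisms of $\cC$ in $X$, and natural for
\emph{all module maps} in $M$. In other words, the free module functor is central.

For a map $f:X\to Y$ of free modules, let $\langle f\rangle\subset A$ be the smallest
subobject such that $X\to Y\ot A$ factors through $Y\ot\langle f\rangle$. Both
$\langle ff'\rangle$ and $\langle f\ot f'\rangle$ lie in
$\langle f\rangle\langle f'\rangle$. We call $A\ne0$ a \emph{domain} if the product of
nonzero subobjects is nonzero. An ideal is \emph{prime} if the quotient is a domain.
A graded algebra is regarded as an algebra in the category of graded objects. Its
ideals and modules are then graded, and we suppress shifts of degree.

\medskip
{\bf 2.4.} For $\pi\in S_n$ let $T_\pi$ be the positive lift of $\pi$ to the braid group,
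acting on $Y^{\ot n}$. The operator $\beta_i=c_1c_2\cdots c_{i-1}$ moves the $i$-th
factor to the front. It is an instance of $e$, so it is natural for module maps in that
factor. Each $T_\pi$ is uniquely $(1\ot T_{\pi'})\beta_i$ with $\pi'\in S_{n-1}$. Hence a
nontrivial linear combination of the $T_\pi$ has the form
\begin{equation}\label{rel}
\Theta=\sum_{i=1}^n(1\ot w_i)\,\beta_i ,
\end{equation}
where the $w_i$ are combinations of the $T_{\pi'}$, at least one of them nontrivial.

Let $\nu(Y)$ be the least $n$ for which some such $\Theta$ vanishes on $Y^{\ot n}$. It
is finite under moderate growth, because $n!$ eventually exceeds $\dim\End(Y^{\ot n})$.

\section{The tensor category of a domain}

In this section $\cB$ is a finitely generated braided tensor category of moderate growth
over any field, and $A$ is a domain in $\cB$. A module is \emph{torsion} if it is a union
of submodules, each killed by a nonzero ideal. Torsion modules form a localizing
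subcategory. Let $\cG$ be the quotient category. Free modules have no torsion, so a
nonzero map between them stays nonzero in $\cG$.

The tensor product and $e$ descend to $\cG$, since maps with torsion kernel and cokernel
remain such after tensoring. For surjections this follows from right exactness. An
injection of this kind is a filtered union of injections $M\subset M'$ with
$IM'\subset M$ for some ideal $I\ne0$. The multiplication $I\ot M'\to M$ then shows
that $I$ kills the kernel of $M\ot N\to M'\ot N$, and likewise on the other side.

The unit of $\cG$ is simple. Every object is a sum of images of free objects. In
particular, if $M\neq0$ then $\one\subset M\ot X$ for some free $X$. Let $\cD(A)$ be the
full subcategory of subquotients of free objects.

\hd{Proposition 1.} {\it $\cD(A)$ is a tensor category of moderate growth over the field
$\End_\cG(\one)$, and it has a dimension function.}

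\medskip
Thus $\cB\to\cD(A)$ is a central tensor functor, and every object of $\cD(A)$ is a
quotient of a free one.

For a subobject $U\subset Y$ in $\cG$ with $Y$ free, let $\nu(U)$ be the least $n$ such
that some combination (\ref{rel}) vanishes on the image of $U^{\ot n}$. It is monotone in
$U$, and $\nu(0)=1$.

\hd{Lemma 1.} {\it Let $U\subsetneq U'\subset Y$.

{\rm(a)} If $U'/U\cong\one$, then $\nu(U)<\nu(U')$.

{\rm(b)} Some map from $Y$ to a free object vanishes on $U$ but not on $U'$.}

\hd{Proof.} (a) Take a relation (\ref{rel}) of degree $n=\nu(U')$ on $U'$, with $w_j$
nontrivial. Restrict all inputs except the $j$-th to $U$, and project the first output to
$Y/U$. By naturality the terms with $i\ne j$ vanish. The $j$-th term factors through
$U'/U=\one$ in its $j$-th input. There it is the tensor product of $w_j$ with the
inclusion $\one\to Y/U$. So $w_j$ vanishes on $U^{\ot(n-1)}$.

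(b) After tensoring with a free object, which can be removed afterwards by duality, we
may assume $\one\subset U'/U$. Take a relation $\Theta$ of degree $n=\nu(U)$ on $U$, with
$w_j$ nontrivial. By right exactness $\Theta$ induces a map
\[
U^{\ot(j-1)}\ot(Y/U)\ot U^{\ot(n-j)}\longrightarrow Y^{\ot n}.
\]
Restrict the middle input to $\one$ and project the first output to $Y/U$. As in (a), we
obtain $w_j$ on $U^{\ot(n-1)}$, which is nonzero by minimality of $n$. It stays nonzero
after composing with $f^{\ot(n-1)}$ for a suitable $f:X\to U$ with $X$ free. Transposing
the copies of $X$ gives a map from $Y/U$ to a free object which is nonzero on $\one$.\fin

\noindent{\bf Proof of Proposition 1.} \emph{Step 1: a weight.} Let $u(M)$ be the largest
number of factors isomorphic to $\one$ in a finite filtration of $M\in\cD(A)$. It is
additive on exact sequences, and $u(Y)<\nu(Y)$ by Lemma 1(a).

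Choose $G\in\cB$ containing $\one$ such that every object of $\cB$ is a subquotient of a
power of $G$. Choose $b\geq1$ with $\dim\End(G^{\ot m})\le b^m$ for all $m$. From
$n!>(n/3)^n$ we get $u(G^{\ot m})\le3b^m$. Therefore
\[
M\mapsto\sum_{m\ge0}(2b)^{-m}\,u(G^{\ot m}\ot M)
\]
is finite. After normalization it lies in the set of additive functions $\delta\ge0$ on
$\cD(A)$ with $\delta(\one)=1$ and $\delta(G\ot M)\le2b\,\delta(M)$. This set is convex
and compact for pointwise convergence. By the Schauder--Tychonoff theorem the map
$\delta\mapsto\delta(G\ot-)/\delta(G)$ has a fixed point. So for some $\lambda$ the compact
convex set of normalized additive $\delta\ge0$ with $\delta(G\ot-)=\lambda\delta$ is
nonempty. Fix an extreme point $\delta$ of it.

If $X\in\cB$ is a subquotient of $G^{\ot m}$, then $\delta(X\ot-)$ and
$\lambda^m\delta-\delta(X\ot-)$ are nonnegative solutions of the same eigenvalue
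equation, because $X\ot G\cong G\ot X$. By extremality,
\begin{equation}\label{eig}
\delta(X\ot M)=\delta(X)\delta(M)\qquad\text{for free }X.
\end{equation}
In particular $\delta(M)>0$ for $M\ne0$.

\emph{Step 2: intersections of images.} We claim that for maps $f:X\to Y$ and
$g:X'\to Y'$ of free objects,
\begin{equation}\label{cap}
\im(f\ot1_{Y'})\cap\im(1_Y\ot g)=\im(f\ot g).
\end{equation}
For $0\ne N\in\cD(A)$ put $r_N(f)=\delta(\im(f\ot1_N))/\delta(N)$. By (\ref{eig}) and the
naturality of $e$ we have $r_{Y'\ot N}=r_N$. The pointwise closure $\Sigma$ of the set of
functions $r_N$ is compact. It is convex, as one sees by taking direct sums. Well-order
the maps $f$, and let $r$ be the lexicographically least element of $\Sigma$. If $r$ is
pointwise at least a convex combination of elements of $\Sigma$, then each element with a
positive coefficient equals $r$.

Take a net with $r_N\to r$. Let $N'$ and $N''$ be the image and cokernel of $g\ot1_N$. The
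exact sequence $0\to N'\to Y'\ot N\to N''\to0$ gives, for all $f$,
\[
\delta(Y')\,r_N(f)\ \ge\ \frac{\delta(N')}{\delta(N)}\,r_{N'}(f)+
\frac{\delta(N'')}{\delta(N)}\,r_{N''}(f),
\]
where a term with a zero object is omitted. The two coefficients tend to $r(g)$ and
$\delta(Y')-r(g)$. By the choice of $r$, after passing to a subnet,
\[
\frac{\delta(\im(f\ot1_{N'}))}{\delta(N)}\to r(g)r(f),\qquad
\frac{\delta(\im(f\ot1_{N''}))}{\delta(N)}\to(\delta(Y')-r(g))\,r(f).
\]
Put $J_N=\im(f\ot1\ot1_N)\cap\im(1\ot g\ot1_N)$. It is the kernel of the surjection
$\im(f\ot1\ot1_N)\to\im(f\ot1_{N''})$. Also $\im(f\ot1_{N'})=\im(f\ot g\ot1_N)$. Hence
\begin{equation}\label{small}
\delta\big(J_N/\im(f\ot g\ot1_N)\big)\big/\delta(N)\to0 .
\end{equation}
Suppose (\ref{cap}) fails. Choose a map $h:Z\to Y\ot Y'$ from a free object which lands
in the left side but not in the right side. By Lemma 1(b) there is
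$\varphi:Y\ot Y'\to Z'$, with $Z'$ free, such that $\varphi(f\ot g)=0$ and
$\varphi h\ne0$. The image of $h\ot1_N$ lies in $J_N$, so (\ref{small}) gives
$r(\varphi h)=0$. On the other hand, the transpose $Z'^*\ot Z\to\one$ of $\varphi h$ is
onto. So $N$ is a quotient of $Z'^*\ot\im(\varphi h\ot1_N)$, and
$r_N(\varphi h)\ge1/\delta(Z'^*)$. This contradiction proves (\ref{cap}).

\emph{Step 3: exactness.} The map $\one\to Y\ot X^*$ that corresponds to $f:X\to Y$
factors through both $f\ot1$ and $1\ot f^*$. By (\ref{cap}) it lands in $\im(f\ot f^*)$.
So there are a free $Z$, an epimorphism $v:Z\to\one$ and a map $h:Z\ot Y\to X$ with
\[
f\,h\,(1\ot f)=v\ot f .
\]
Let $M=\coker f$. Then $v\ot1-fh$ induces a map $Z\ot M\to Y$ that lifts $v\ot1_M$. Let
$N\to N_1$ be injective and let $K$ be the kernel of $M\ot N\to M\ot N_1$. Since
$Y\ot N\to Y\ot N_1$ is injective, $Z\ot K$ maps to zero in $Y\ot N$. Thus the epimorphism
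$v\ot1_K$ is zero, and $K=0$. The mirror argument applies to $N\ot M$. Every object of
$\cG$ is a filtered colimit of such cokernels $M$, so the tensor product of $\cG$ is
biexact.

\emph{Step 4: finite length.} By (F3), images of maps between free objects are rigid. A
strictly increasing chain of such images in $X$, with $s$ steps, has nonzero rigid
factors $M_1,\dots,M_s$. Then $X\ot X^*$ has a filtration with all $M_i\ot M_i^*$ among its
factors, and each of these contains $\one$. So $s\le u(X\ot X^*)$. It follows that $X$ has
finite length and that all its subquotients are rigid. The bound $u(G^{\ot m})\le3b^m$
gives moderate growth.

Finally, for a subquotient $M$ of a free $X$, the function $\delta(-\ot M)$ is now
additive. It solves the eigenvalue equation of Step 1 and is at most $\delta(X)\delta$. By
extremality it equals $\delta(M)\delta$. So $\delta$ is a dimension function.\fin

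\noindent{\bf Remark.} Take $A=\overline\Bbbk\ot\one$. Then $\cD(A)$ is braided, and we get
a braided tensor functor to a category of moderate growth over $\overline\Bbbk$. We call
this \emph{extension of scalars}.

\medskip
We also need a form of Nakayama's lemma.

\hd{Lemma 2.} {\it Let $\fp$ be a prime ideal of a commutative algebra $A$ in $\cB$. Let
$f:X\to Y$ be a map of free $A$-modules which becomes surjective in $\cD(A/\fp)$. Then
$\coker f$ is killed by an ideal not contained in $\fp$.}

\hd{Proof.} Take a relation (\ref{rel}) on $Y$ of degree $n=\nu(Y)$, and the least $j$ for
which $w_j$ is nontrivial. For $i>j$ the braid relations give
$\beta_i\beta_j^{-1}=(1\ot\beta_j^{-1})\beta_i$. Therefore
\[
1\ot w_j=-\sum_{i>j}(1\ot w_i\beta_j^{-1})\,\beta_i .
\]
Compose with $1\ot f^{\ot(n-1)}$ and project the first output to $M=\coker f$. The right
side vanishes. So $1_M\ot\psi=0$ for $\psi=w_jf^{\ot(n-1)}$, which means that
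$\langle\psi\rangle$ kills $M$. Since $w_j\neq0$ and $f$ is onto in $\cD(A/\fp)$, we have
$\langle\psi\rangle\not\subset\fp$.\fin

\section{Triangular form of the braiding}

Let $\Bbbk$ be algebraically closed. Let $\cC$ be a braided tensor category of moderate
growth generated by nonzero objects $V_1,\dots,V_k$. We call this list \emph{terminal} if
\[
W=V_1\ot V_1^*\ot\dots\ot V_k\ot V_k^*
\]
generates a finite tensor category.

Let $F:\cC\to\cD$ be a central tensor functor to a category with a dimension function.
Let $\cD_0\subset\cD$ be the tensor subcategory generated by the simple subquotients of
the $FV_j$. A subobject $K\subset FX$ is \emph{stable} if
\begin{equation}\label{st}
e_{X,m}(K\ot m)=m\ot K
\end{equation}
for all $m\in\cD_0$. Either inclusion in (\ref{st}) implies equality, by comparing
dimensions. The objects $m$ satisfying (\ref{st}) are therefore closed under sums, tensor
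products and subquotients. They are closed under duals, by transposition. So it is enough
to check one inclusion for the simple subquotients of the $FV_j$.

\hd{Proposition 2.} {\it Suppose the list is not terminal.

{\rm(a)} There is such a functor $F$, with $\cD$ of moderate growth over an extension of
$\Bbbk$, for which some $FV_j$ has a nonzero proper stable subobject.

{\rm(b)} Assume Theorem 1, and let $d$ be a dimension function on $\cC$. Then $\cD$ can be
chosen over $\Bbbk$, with a dimension function $\delta$ such that $\delta(FX)=d(X)$.}

\hd{Proof.} \emph{Step 1: the algebra.} Let $\cB=\cC\boxtimes\cC^{\rm rev}$, where the
second factor has the inverse braiding. Write $X_l=X\boxtimes\one$ and
$X_r=\one\boxtimes X$. Let $L=\int^XX\boxtimes X^*$ be the canonical algebra. (If $\cC$
consists of comodules over a Hopf algebra, $L$ is that Hopf algebra as a bicomodule.) It
carries the universal natural transformation $X_l\to X_r\ot L$. Its product makes the
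resulting maps of free modules $g_X:X_l\to X_r$ monoidal in $X$, hence invertible.
Naturality with respect to the braiding reads
\begin{equation}\label{rtt}
(g_X\ot g_Y)\,(c_{Y,X})_l=(c_{Y,X})_r\,(g_Y\ot g_X).
\end{equation}
This is the relation $RTT=TTR$, and it says that $L$ is commutative in $\cB$.

Adjoin central variables $s_j,s_j'$ for $1\le j\le k$. Let $O$ be the
$\mathbb Z^{2k}$-graded subalgebra of $L[s_1,s_1',\dots,s_k,s'_k]$ generated by the
subobjects $\langle g_j\rangle$ and $\langle g_j'\rangle$, where
\[
g_j=s_j\,g_{V_j},\qquad g_j'=s_j'\,g_{V_j}^{-1}.
\]
These are maps of free $O$-modules. Both of their composites are multiplication by
$t_j=s_js_j'$, so $t_j\in O$. The element $t=t_1\cdots t_k$ is not a zero divisor. Let
$\fa$ be the ideal generated by $\prod_j\langle g_j\rangle\langle g'_j\rangle$.

We claim that $tO$ contains no power of $\fa$. Put
$E=\prod_j\langle g_{V_j}\rangle\langle g_{V_j}^{-1}\rangle\subset L$. It contains $\one$
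and $\langle g_W\rangle$, and it is a quotient of $W\boxtimes W^*$. The component of $O$ of
degree $(n,\dots,n)$ is $E^nt^n$. If $\fa^{n+1}\subset tO$, then $E^{n+1}=E^n$. So for every
$m$ the map $g_{W^{\ot m}}$ embeds $(W^{\ot m})_l$ in $(W^{\ot m})_r\ot E^n$. Apply a
faithful exact functor to vector spaces in the second factor of $\cB$. We find that
$W^{\ot m}$ is a subquotient of a sum of copies of $W^{\ot n}$. Since $W\cong W^*$, the
list is terminal by (F1). This proves the claim.

\emph{Step 2: the prime.} By Zorn's lemma there is an ideal $\fp_1$ maximal among those
which contain $t$ and contain no power of $\fa$. It is prime. Let $\fp_0\subset\fp_1$ be a
minimal prime over $tO$. We take $\fp=\fp_0$ in case (a) and $\fp=\fp_1$ in case (b). In
both cases the following holds.
\begin{itemize}
\item[$(*)$] For each finitely generated ideal $I\subset\fp$ there is $n$ such that every
subobject $J\subset O$ with $tJ\subset I^n$ lies in $\fp$.
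\end{itemize}
In case (a) there are $m$ and a finitely generated ideal $J_0\not\subset\fp$ with
$J_0I^m\subset tO$. Otherwise an ideal maximal among those containing $t$ and none of
these products would be a prime strictly smaller than $\fp_0$. Now $tJ\subset I^{2m}$ gives
$tJJ_0^2\subset t^2O$. So $JJ_0^2\subset\fp$, and $J\subset\fp$.

In case (b) apply Theorem 1 to the ideal $\bigoplus_n(I^n\cap tO)$ of the Rees algebra
$\bigoplus_nI^n$. It is finitely generated, so $I^n\cap tO\subset tI$ for large $n$. Then
$tJ\subset I^n$ gives $J\subset I$.

\emph{Step 3: the subobject.} Put $\cD=\cD(O/\fp)$, and let $FX$ be the image of $X_l$.
A bar denotes the image of a map in $\cD$. Since $\fa\not\subset\fp$, all $\bar g_i$ and
$\bar g_i'$ are nonzero. Choose $j$ with $t_j\in\fp$, and write $V=V_j$. Then
$\bar g_j\bar g_j'=0$, so
\[
K=\ker\bar g_j\subset FV
\]
is nonzero and proper. We show that it is stable.

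Choose a map of free $O$-modules $\kappa:Z\to V_l$ with $\im\bar\kappa=K$. Let $I$ be the
ideal generated by $\langle g_j\kappa\rangle$. Then $I\subset\fp$. Let $V^\vee$ be the dual
of $V_r$, with evaluation ${\rm ev}:V_r\ot V^\vee\to\one$. For an $O$-module $M$ consider
\[
D_M=(1_M\ot{\rm ev})(1_M\ot g_j\ot1)(e_{V_l,M}\ot1)(\kappa\ot1_M\ot1):\
Z\ot M\ot V^\vee\to M ,
\]
and its iterates $D_M^n:Z^{\ot n}\ot M\ot(V^\vee)^{\ot n}\to M$. The same formula defines
$D_M$ for $M\in\cD$. These maps are natural in $M$. For $M\in\cD$ we have $D_M=0$ exactly
when $e(K\ot M)\subset M\ot K$.

Let $X=V_i$. By (\ref{rtt}),
\[
g_iD_{X_l}=D'(1\ot g_i\ot1),\qquad
D'=(1\ot{\rm ev})\big((c_{V,X})_r\ot1\big)(g_j\kappa\ot1\ot1).
\]
Here $\langle D'\rangle\subset I$. Iterating, and then composing with $g_i'$, we obtain
\[
t_i\,\langle D_{X_l}^n\rangle\subset I^n\qquad\text{for all }n .
\]
By $(*)$, $D^n_{FX}=0$ for some $n$. Hence $D_m^n=0$ for every subquotient $m$ of $FX$. If
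$m$ is simple and $D_m\ne0$, then $D_m$ is onto, and so is $D_m^n$, which is impossible.
Thus $D_m=0$ for all simple subquotients, and $K$ is stable. With Proposition 1 this
proves (a).

\emph{Step 4: the dimension function in case {\rm(b)}.} Let $A=O/\fp_1$ and
$\mathbf n=(n,\dots,n)$. Every nonzero ideal of $A$ contains the image of a power of $\fa$.
So a finitely generated torsion module vanishes in degree $\mathbf n$ for large $n$, while
$A_{\mathbf n}\ne0$. An endomorphism of the unit of $\cD$ acts on $A_{\mathbf n}$ for large
$n$. Hence it is algebraic over $\Bbbk$, and $\End(\one)=\Bbbk$.

By Theorem 1, finitely generated $A$-modules form an abelian category, and $\cD$ is its
quotient by torsion modules. Extend $d$ to $\cB$ by $d(X\boxtimes Y)=d(X)d(Y)$. If $Q$ is
one of the $2k$ generating components of $A$, of degree $\varepsilon$, then $A_\gamma\ot Q$
maps onto $A_{\gamma+\varepsilon}$ for $\gamma\ge0$, and $A_\gamma$ embeds in
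$A_{\gamma+\varepsilon}\ot Q^*$. So $d(M_{\mathbf n})/d(A_{\mathbf n})$ is bounded for each
finitely generated $M$. Its limit along a nonprincipal ultrafilter is an additive function
$\delta\ge0$ on $\cD$ with
\[
\delta(\one)=1,\qquad\delta(X\ot M)=d(X)\delta(M)\quad(X\in\cB).
\]
Every object of $\cD$ is a subquotient of some $X\in\cB$ placed in degree zero. Indeed, the
shift of the unit by $\varepsilon$ is a quotient of $Q$, and its inverse embeds in $Q^*$. So
the functions $\delta$ with these properties form a nonempty compact convex set. An extreme
point is a dimension function, as at the end of the proof of Proposition 1.\fin

\section{Passage to the diagonal blocks}

For a list $V_1,\dots,V_k$ let $\bS$ be the quotient of $T=T(V_1\oplus\dots\oplus V_k)$ by
the relations
\begin{equation}\label{tw}
(1-c_{V_i,V_j})(V_i\ot V_j)=0\qquad(i\ge j).
\end{equation}
This is the braided tensor product $S(V_1)\ot\dots\ot S(V_k)$. It need not be commutative.
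Unless stated otherwise, its left ideals are graded by total degree.

Let $F$ be as in Proposition 2. In each $FV_j$ choose a maximal chain of stable subobjects.
Every factor $M$ of such a chain lies in $\cD_0$. Indeed, the largest subobject
$M_0\subset M$ which lies in $\cD_0$ is nonzero. It is stable, because for $m\in\cD_0$ the
transpose of $e:M_0\ot m\to m\ot M$ is a map to $M$ from an object of $\cD_0$. So $M_0=M$.

With the half-braidings induced by $e$, the factors are objects of the braided category
$\cZ(\cD_0)$. List them as $V_1',\dots,V'_{k'}$, ordered first by $j$ and then from the
bottom of each chain. Write $V_a'=U_a/U_a^-$, where $U_a^-\subset U_a$ are consecutive terms
of a chain. The $V'_a$ generate a braided tensor category of moderate growth. Extend its
scalars to an algebraically closed field and call the result $\cC'$. Let $\bS'$ be the
algebra (\ref{tw}) of the new list. In case (b) of Proposition 2 no extension is needed, and
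$\delta$ restricts to a dimension function on $\cC'$.

\hd{Proposition 3.} {\it There is a strictly increasing map $N\mapsto N'$ from left ideals of
$\bS$ to left ideals of $\bS'$. The length of $(\bS/N)_n$ is at most that of
$(\bS'/N')_n$. In case {\rm(b)}, $d((\bS/N)_n)=\delta((\bS'/N')_n)$.}

\hd{Proof.} The \emph{content} of a word in the letters $1,\dots,k'$ records how often each
letter occurs. For two contents of the same length, put $\alpha\prec\beta$ if the least
letter at which they differ occurs more often in $\alpha$. This is a total order compatible
with addition. Replacing a letter by a smaller one lowers the content.

Filter $FT_n$ by the sums of the objects $U_{a_1}\ot\dots\ot U_{a_n}$ over words of content
at most $\alpha$. The filtration is multiplicative, its terms are stable, and
\[
\gr FT=T(V_1'\oplus\dots\oplus V'_{k'}).
\]
For a subobject $X\subset T_n$, the object $FX$ is stable. So $\gr FX$ is a subobject of
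$\gr FT_n$ in $\cZ(\cD_0)$. The map $X\mapsto\gr FX$ is strictly increasing. It takes left
ideals to left ideals and two-sided ideals to two-sided ideals. In case (b) it preserves
dimensions.

It remains to check that the ideal of relations of $\bS$ goes to an ideal containing the
relations of $\bS'$. Let $a\ge b$, with $U_a\subset FV_i$ and $U_b\subset FV_j$. Then
$i\ge j$. By naturality $c$ maps $U_a\ot U_b$ into $U_b\ot FV_i$. Since $U_a$ is stable and
$V_b'\in\cD_0$,
\[
c(U_a\ot U_b)\subset U_b\ot U_a+U_b^-\ot FV_i .
\]
The last term consists of words containing a letter smaller than $b$. Their content is
smaller than that of $ab$. So the initial form of the relation $(1-c)(U_a\ot U_b)$ is the
relation $(1-c_{V_a',V'_b})(V_a'\ot V_b')$.\fin

The next lemma shows that the construction cannot be repeated indefinitely.

\hd{Lemma 3.} {\it Let $V_a'$ be a factor of $FV$, where $V=V_j$. Then
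$\nu(V_a')\le\nu(V)$. The inequality is strict if $FV$ has at least two factors.}

\hd{Proof.} Let $\iota:U_a\to FV$ and $p:FV\to FV/U_a^-$ be the natural maps. For
$\pi\in S_m$, the map $p^{\ot m}T_\pi\iota^{\ot m}$ is the composite
\[
U_a^{\ot m}\twoheadrightarrow(V_a')^{\ot m}\xrightarrow{\ T_\pi\ }(V_a')^{\ot m}
\hookrightarrow(FV/U_a^-)^{\ot m}.
\]
This follows by induction from $T_\pi=(1\ot T_{\pi'})\beta_i$. Indeed, by stability
$(p\ot1)\beta_i$ maps $U_a^{\ot m}$ to $V_a'\ot U_a^{\ot(m-1)}$ and induces $\beta_i$ on
$(V'_a)^{\ot m}$. The weak inequality follows.

Let $n=\nu(V)$, and let $\Theta$ be a relation of degree $n$ on $V$. For the strict
inequality we need a nontrivial combination $w$ of degree $n-1$ with
$p^{\ot(n-1)}w\,\iota^{\ot(n-1)}=0$.

Suppose $U_a\ne FV$. Write $\Theta$ as in (\ref{rel}), with $w_i$ nontrivial. Put the $i$-th
input in $U_{a+1}$ and the others in $U_a$, and project the first output to $FV/U_a$. Only
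the $i$-th term survives. By stability $\beta_i$ maps
$U_a^{\ot(i-1)}\ot V'_{a+1}\ot U_a^{\ot(n-i)}$ onto $V'_{a+1}\ot U_a^{\ot(n-1)}$. Hence
$w_i\iota^{\ot(n-1)}=0$.

Suppose $U_a=FV$, and let $m\subset U_a^-$ be the lowest factor. Use the other coset
decomposition,
\[
\Theta=\sum_i c_ic_{i+1}\cdots c_{n-1}\,(w_i\ot1),
\]
again with some $w_i$ nontrivial. Put the last input in $m$, and apply $p$ to all outputs
except the $i$-th. Only the $i$-th term survives. Since $U_a^-$ is stable, this term is
$(p^{\ot(n-1)}w_i)\ot1_m$ followed by a monomorphism. Hence $p^{\ot(n-1)}w_i=0$.\fin

\section{Terminal lists and proof of the theorems}

The field is algebraically closed in Lemma 4 and Proposition 4. A graded quotient of $S(V)$
is \emph{just infinite} if it has infinite length and all its proper graded quotients have
finite length. It is then a domain. By Zorn's lemma, every graded quotient of infinite
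length has a just infinite quotient.

\hd{Lemma 4.} {\it Let $\cA=\bigoplus_{n\in\mathbb Z}\cA_n$ be a finitely generated graded
braided tensor category of moderate growth, with $\cA_0$ finite. Let $V\in\cA_1$, and let
$A$ be a just infinite quotient of $S(V)$. Let $\Gamma=\bigoplus\Gamma_n$ be the right adjoint
of $F:\cA\to\cD(A)$, with values in $\Ind\cA$. Put $B=\Gamma(\one)$.

{\rm(a)} $\cD(A)$ is a finite tensor category over $\Bbbk$, and $\Gamma$ is exact.

{\rm(b)} $B_{-n}B_n=B_0$ for all $n$, and $B_n=A_n$ for large $n$.

{\rm(c)} For $M\ne0$, each $\Gamma_n(M)$ is nonzero and has finite length. If $d$ is a
dimension function on $\cA$, then $d(\Gamma_nM)=\lambda^nd(\Gamma_0M)$ for some $\lambda>0$.}

\hd{Proof.} An endomorphism of the unit of $\cD(A)$ acts on $A_n$ for large $n$. So it is
algebraic, and $\End(\one)=\Bbbk$. Multiplication gives an epimorphism $FV\to\one$, and
dually $\one\subset FV^*$. Hence every object of $\cD(A)$ is a subquotient of $FX$ with
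$X\in\cA_0$. By (F1) the category $\cD(A)$ is finite. By (F2), $FP$ is projective, where $P$
is the projective cover of $\one$ in $\cA_0$. The objects $P\ot X$ are projective generators
of $\cA$, and their images are projective. This proves (a).

By rigidity, $\Gamma(M\ot FX)=\Gamma(M)\ot X$ as left $B$-modules. The functor $\Gamma_0$ is a
right adjoint between finite categories, so it takes values of finite length. By the
formula, so do all $\Gamma_n$.

If $X\subset B$ is nonzero of finite length, then $FX\to\one$ is onto. Applying $\Gamma$ gives
$BX=B$. Taking $X=A_n$ with $n\ge0$ shows that $B_{\pm n}\ne0$ and $B_n=B_0A_n$. Taking $X=B_n$
gives $B_{-n}B_n=B_0$. The module $B/A$ is torsion and $B_0$ has finite length, so
$B_0A_n\subset A$ for large $n$. This proves (b). It follows that a graded $B$-module is
generated by each of its components. As $\Gamma(M)\ne0$ for $M\ne0$, all $\Gamma_n(M)$ are
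nonzero.

Put $\phi_n=d\circ\Gamma_n$. Choose $X\in\cA_0$ such that tensoring with $FX$ has a strictly
positive matrix in the basis of simple objects of $\cD(A)$. Each $\phi_n$ is a positive
eigenvector of the transposed matrix. By the Perron--Frobenius theorem
$\phi_n=\lambda_n\phi_0$. The identity $\phi_n(FV)=d(V)\phi_{n-1}(\one)$ shows that
$\lambda_n/\lambda_{n-1}$ is constant.\fin

\noindent{\bf Proposition 4.} {\it Let the list $V_1,\dots,V_k$ be terminal. Then the left
ideals of $\bS$ satisfy the ascending chain condition, and the length of $\bS_n$ is
polynomially bounded. For a dimension function $d$ and a left ideal $N$, the series
$\sum d(N_n)z^n$ has the form {\rm(\ref{rat})}.}

\hd{Proof.} Passing to initial forms with respect to the content, we may restrict to
$\mathbb Z^k$-graded left ideals. Replace $\cC$ by the category of $\mathbb Z^k$-graded objects
generated by the $V_j$, with $V_j$ placed in the $j$-th basis degree. Let $\cA^{(j)}$ be the
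subcategory generated by $V_j$. Its degree zero part is generated by $V_j\ot V_j^*$ and is
finite. Let $J$ be the set of $j$ for which $S(V_j)$ has infinite length.

We shall tensor $\bS$ with an auxiliary object so that it becomes a finitely generated module
over an ordinary polynomial ring.

\emph{Step 1: commuting operators.} Suppose algebras $A$ and $A'$ act on $N$ through one
algebra, in which their products satisfy $\mu_{A,A'}=\mu_{A',A}\,c_{A,A'}$. Let
$x:m\to m\ot A$ and $x':m'\to m'\ot A'$ be morphisms. They define operators on
$m\ot m'\ot N$. For $x'$, let the factor $A'$ act on $N$. For $x$, carry the factor $A$
across $m'$ by $c_{A,m'}$ and let it act on $N$. These operators commute. Indeed, by
naturality of $c$, both composites are obtained by applying $x\ot x'$, then $c_{A,m'}$, then
$\mu_{A,A'}$ and the action.

\emph{Step 2: one factor.} Fix $j\in J$. Apply Lemma 4 to $\cA^{(j)}$ and a just infinite
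quotient of $S(V_j)$. We get a finite category $\cD$, functors $F$ and $\Gamma$, and an algebra
$B^{(j)}$. The algebra $A=FS(V_j)$ is graded and commutative in the finite braided category
$\cZ(\cD)$. Let $P$ be the projective cover of $\one$ in $\cZ(\cD)$.

Let $A/\fp$ be any just infinite quotient. Apply Lemma 4 again, now to $A/\fp$ and the category
of $\mathbb Z$-graded objects of $\cZ(\cD)$. The unit placed in degree one becomes an invertible
object of the finite category $\cD(A/\fp)$, so it has finite order there. By adjunction and
Lemma 4(b) there is a nonzero map $y:\one\to(A/\fp)_a$ for some $a>0$. Lift $1_P\ot y$ to
\[
x:P\to P\ot A_a .
\]
As a map of free modules, $x$ becomes surjective in $\cD(A/\fp)$. By Lemma 2 its cokernel is
killed by a graded ideal not contained in $\fp$.

The sum of these ideals lies in no such $\fp$. So finitely many of them, corresponding to maps
$x_1,\dots,x_r$, have a sum that contains $A_q$ for some $q$. Put $m=P^{\ot r}$. Let $x_s$ act
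on the $s$-th factor, and carry $A$ across the later factors. This gives homogeneous maps
$x_s:m\to m\ot A$ which commute by Step 1. Their joint cokernel on $m\ot A$ vanishes in degrees
at least $q$.

Forget the half-braidings and apply $\Gamma$. We obtain a $B^{(j)}$-module $m_j=\Gamma(m)$ in
$\Ind\cC$ and commuting $B^{(j)}$-linear maps
\[
x_s^{(j)}:m_j\to m_j\ot S(V_j)
\]
of positive degree. Since $\Gamma$ is exact, their joint cokernel on $m_j\ot S(V_j)$ still
vanishes in large degrees.

\emph{Step 3: all factors.} Let $\mathbf m$ be the tensor product of the $m_j$, $j\in J$, in
decreasing order of $j$. Let $N$ be a left ideal of $\bS$. By (\ref{tw}) and Step 1, all the
$x_s^{(j)}$ act on $\mathbf m\ot N$ and commute.

Let $B^{(j)}$ act on $\mathbf m$ from the left, by crossing the earlier factors $m_i$ with
$c_{m_i,B^{(j)}}^{-1}$ and acting on $m_j$. This commutes with all the $x_s^{(i)}$. Only the case
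$i>j$ needs a check. There the extra crossings $c_{S(V_i),B^{(j)}}^{-1}$ and
$c_{S(V_i),B^{(j)}}$ produced by naturality cancel.

Let $\mathcal M$ be the abelian category of objects of $\Ind\cC$ with an action of each
$B^{(j)}$. For $M\in\mathcal M$, let $M^0$ be the sum of the components whose $j$-th degree is
zero for all $j\in J$. The functor $M\mapsto M^0$ is exact. It is faithful by Lemma 4(b). For
$\alpha\in\mathbb Z^k$ we have
\begin{equation}\label{zero}
(\mathbf m\ot N_\alpha)^0=\bigotimes_{j\in J}(m_j)_{-\alpha_j}\ot N_\alpha .
\end{equation}
So $\mathbf m\ot N_\alpha$ has finite length in $\mathcal M$.

Thus $\bigoplus_\alpha\mathbf m\ot\bS_\alpha$ is a graded module in $\mathcal M$ over the
polynomial ring $\Bbbk[x_s^{(j)}]$, with components of finite length. Its quotient by the
variables vanishes as soon as some $\alpha_j$ is large. For $j\notin J$ this is clear. For
$j\in J$ it follows from Step 2, because the factors $V_j$ can be moved to the left in $\bS$.
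Hence the module is finitely generated.

The classical proofs of the Hilbert basis theorem and of the Hilbert--Serre theorem apply to
such modules over a polynomial ring. The map $N\mapsto\mathbf m\ot N$ is strictly increasing.
This gives the chain condition and the polynomial bound on lengths. Moreover,
$\sum_\alpha d((\mathbf m\ot N_\alpha)^0)\,z_1^{\alpha_1}\cdots z_k^{\alpha_k}$ is a polynomial
divided by a product of factors $1-z_j^a$. By (\ref{zero}) and Lemma 4(c), its coefficients are
a fixed positive multiple of $d(N_\alpha)\prod_{j\in J}\lambda_j^{-\alpha_j}$. Substituting
$z_j=\lambda_jz$ for $j\in J$, and $z_j=z$ otherwise, gives (\ref{rat}).\fin

\noindent{\bf Proof of Theorem 1.} Extend scalars so that $\Bbbk$ is algebraically closed. Start
with any list of nonzero objects and the category it generates. While the list is not terminal,
apply Proposition 2(a) and the construction of Section 5. By Lemma 3, each step replaces at least
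one of the numbers $\nu(V_j)$ by finitely many smaller ones, and increases none of the others. A
finite multiset of positive integers admits only finitely many such steps. So we reach a terminal
list. By Propositions 3 and 4, the algebra $\bS$ of the original list satisfies the chain
condition on graded left ideals, and its components have polynomially bounded length.

Apply this to the list $(Y,V)$. The part of $\bS$ of degree one in $Y$ is the free left module
$S(V)\ot Y$. A graded submodule of it, together with the whole part of degree at least two in $Y$,
is a left ideal. Hence graded submodules of $S(V)\ot Y$ satisfy the chain condition. Taking terms
of highest degree gives the same for all submodules. Every module in the statement is a quotient
of some $S(V)\ot Y$.\fin

\noindent{\bf Proof of Theorem 2.} Theorem 1 is now available. Repeat its proof using
Proposition 2(b). Each step preserves the dimensions of the quotients $\bS/N$. So for every list
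and every graded left ideal $N$, the series of $\bS/N$ has the form (\ref{rat}). Taking
differences for the list $(Y,V)$, we get the same for graded quotients of $S(V)\ot Y$. A finitely
generated graded module has a finite filtration whose factors are shifts of such quotients.\fin

\section{The bar complex and braid group homology}

{\bf 7.1.} A vector space with a rigid braid matrix is a comodule over a coquasitriangular Hopf
algebra $(H,r)$ which induces the braiding and is generated by the matrix coefficients
\cite{Sch,Tak}. Divide $H$ by the largest Hopf ideal on which $r$ vanishes in each argument.
The subcomodules of a tensor power are then exactly the \emph{covariant} subspaces, those
preserved when a further tensor factor is braided past them from either side. The
finite-dimensional comodules form a braided tensor category of moderate growth, and the ordinary
dimension is a dimension function.

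For the matrix $R$ of 2.1 the vector $\chi_0$ is invariant. Therefore
\[
\cU=S(\widetilde V)/(\chi_0-1)
\]
is a finitely generated commutative algebra in this category. Filter it by the degree in the
$\chi_i$.

\hd{Proposition 5.} {\it Let $\cU$ be a quantum Lie algebra with rigid $\sigma$, over any field.

{\rm(a)} The covariant left ideals of $\cU$ satisfy the ascending chain condition.

{\rm(b)} The Hilbert series of $\gr\cU$, of the quadratic algebra $T(V)/(\im(1-\sigma))$, and of
the bialgebra with relations $\sigma T_1T_2=T_1T_2\sigma$ are rational of the form
{\rm(\ref{rat})}.

{\rm(c)} For all finite-dimensional right and left $\cU$-modules $M$ and $M'$, covariant or not,
the bar homology $\Tor_i^\cU(M,M')$ is finite-dimensional for every $i$.}

\hd{Proof.} We may assume that $\Bbbk$ is algebraically closed. Part (a) is Theorem 1. Part (b) is
Theorem 2. Indeed, $\gr\cU$ is a graded quotient of $S(\widetilde V)$ by a covariant ideal, the
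second algebra is $S(V)$, and the third is $S(V\boxtimes V^*)$ in $\cC\boxtimes\cC^{\rm rev}$.

Put $A=\gr\cU$. By Theorem 1 the trivial $A$-module has a resolution by modules $A\ot X_i$ with
$\dim X_i<\infty$. These are free in the ordinary sense, so $\Tor_i^A(\Bbbk,\Bbbk)$ is
finite-dimensional. Filter the bar complex of $\cU$ by degree, with $M$ and $M'$ in degree zero.
The spectral sequence gives
\[
\dim\Tor_i^\cU(M,M')\le\dim M\cdot\dim M'\cdot\dim\Tor_i^A(\Bbbk,\Bbbk),
\]
which proves (c).\fin

{\bf 7.2.} The inclusions of braid groups $B_m\times B_n\to B_{m+n}$ make
\[
\mathcal H=\bigoplus_j\mathcal H_j,\qquad \mathcal H_j=\bigoplus_nH_j(B_n,V^{\ot n}),
\]
an algebra in the category of comodules, with $\mathcal H_0=S(V)$. It is braided commutative up to
sign, since the two inclusions of $B_m\times B_n$ are conjugate.

\hd{Proposition 6.} {\it For every rigid braid matrix and every $j$, the $S(V)$-module
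$\mathcal H_j$ is finitely presented. In particular the stabilization map
\[
V\ot H_j(B_{n-1},V^{\ot(n-1)})\to H_j(B_n,V^{\ot n})
\]
is onto for large $n$, and $\sum_n\dim H_j(B_n,V^{\ot n})\,z^n$ is rational of the form
{\rm(\ref{rat})}.}

\hd{Proof.} Again let $\Bbbk$ be algebraically closed. Ellenberg, Tran and Westerland
\cite[\S4]{ETW} identify the algebra $\mathcal H$ with the Ext algebra of the quantum shuffle
algebra of $V^*$, with the dual braiding twisted by a sign. Equivalently, $\mathcal H$ is the
homology of a cobar complex $\Omega$. As an algebra, $\Omega$ is free on the spaces $V^{\ot n}$,
$n\ge1$, placed in homological degree $n-1$. Its differential is made of braid operators, so
$\Omega$ is a complex of comodules. We have a spectral sequence
\[
E^2_{p,q}=\Tor_p^{\mathcal H}(\Bbbk,\Bbbk)_q\ \Longrightarrow\ \Tor^\Omega_{p+q}(\Bbbk,\Bbbk),
\]
where $q$ is the homological degree in $\mathcal H$. Its limit is finite-dimensional in each
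degree, because $\Omega$ is free on finitely many generators in each degree.

Let $j\ge1$, and suppose that $\mathcal H_i$ is finitely generated for $i<j$. By Theorem 1,
finitely generated covariant modules over $\mathcal H/\mathcal H_{\ge j}$ are Noetherian. So
$E^2_{p,q}$ is finite-dimensional for $q<j$. The term $E^2_{1,j}$ supports no differentials, and
receives them only from finitely many terms with $q<j$. Hence it is finite-dimensional.

This term is the space of indecomposables of $\mathcal H$ in degree $j$. By braided commutativity,
$\mathcal H_j$ is then generated over $S(V)$ by a finite-dimensional comodule lifting it, together
with products of generators of lower homological degrees. So all $\mathcal H_j$ are finitely
generated. Theorems 1 and 2 give the remaining statements.\fin

\section{Conclusion}

We have proved the Hilbert basis theorem in every braided tensor category of moderate growth, and
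rationality of Hilbert series for every dimension function. The main tool is a degeneration. At
infinity of the quantum group the matrix of generators acquires a kernel, and this kernel makes
the braiding block triangular. Linear relations among positive braids bound the number of such
steps, and the last step is controlled by finite tensor categories.

For quantum Lie algebras the only hypothesis is rigidity of $\sigma$. The restriction to covariant
ideals in Proposition 5(a) is necessary. Gurevich's Hecke symmetries of height two \cite{Gur} give
algebras with Hilbert series $1/(1-Nz+z^2)$. For $N\ge3$ they grow exponentially, so they are not
Noetherian as ordinary rings \cite{SZ}. The same examples show that the numbers $\lambda_i$ in
(\ref{rat}) can be irrational.

The argument gives no bound on the degrees of generators. It would be interesting to know whether
the stabilization in Proposition 6 begins at a value of $n$ that is linear in $j$.

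\end{document}
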